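\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Quasiperiodic Media Without Minimal Phase Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} In a periodic medium, the Allen-Cahn energy has a plane-like global minimizer in every direction. This paper shows that no such theorem holds in quasiperiodic media, even analytic ones with Diophantine frequencies. In every dimension $N\ge2$ we construct an open set of media, containing trigonometric polynomials, in which for almost every phase the only global minimizers are the two constants. The Wulff shape of these media is exactly a rectangular box. The proof uses a profile of a distance function to reduce the energy to a geometric problem, and then moves interfaces along almost periods.

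\section{Introduction}

\subsection{The Setting and the Main Results}
We study ground states of the heterogeneous Allen-Cahn energy
\begin{equation}\label{e.E}
E(u;\Omega):=\int_\Omega\Big[a(x)W(u)+\frac12|\nabla u|^2\Big]dx,\qquad W(u):=(1-u^2)^2,
\end{equation}
where $\Omega\subseteq\RR^N$, $N\ge2$, and $a$ is continuous and bounded between positive constants. A function $u\in H^1_{\rm loc}(\RR^N;[-1,1])$ is a \emph{global minimizer} if $E(u;\Omega)\le E(v;\Omega)$ whenever $\Omega$ is bounded and open and $v-u\in H^1_0(\Omega)$. It is \emph{plane-like} in the direction $\nu\in\mathbb S^{N-1}$ if, for some $L$, we have $\pm u\ge 9/10$ on $\{\pm x\cdot\nu>L\}$.

For periodic $a$, Valdinoci \cite{V} proved that there is a plane-like global minimizer in every direction. This is the diffuse counterpart of the theorems of Moser \cite{Mo}, Bangert \cite{B}, and Caffarelli and de la Llave \cite{CL}. We answer the question of whether the result extends to quasiperiodic media.

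We use the following notation.
\begin{itemize}
\item \underline{Phases:} $\TT^2:=\RR^2/\ZZ^2$. A phase is a point $\phi=(\phi_1,\dots,\phi_N)\in(\TT^2)^N$. We let $\mathcal S$ be the set of complex phases whose $2N$ coordinates have imaginary parts in $(-1,1)$.
\item \underline{Hull functions:} For $M>0$, $\mathcal X_M$ is the space of bounded continuous functions $A(x,\theta)$ on $(\RR^N/M\ZZ^N)\times\mathcal S$ which are holomorphic in $\theta$ and real for real $\theta$, with the supremum norm.
\end{itemize}
Our hypotheses are these.
\begin{itemize}
\item[(H1)] $\omega\in\RR^2$ is badly approximable: for some $c>0$, $\dist(m\cdot\omega,\ZZ)\ge c|m|^{-2}$ for all $m\in\ZZ^2\setminus\{0\}$. An example is $\omega=(2^{1/3},4^{1/3})$.
\item[(H2)] For some $A\in\mathcal X_M$ and some phase $\phi$, the coefficient $a$ is
\[
a_\phi(x):=A\Big(x,\ \phi_1+\frac{x_1}{M}\omega,\ \dots,\ \phi_N+\frac{x_N}{M}\omega\Big).
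\]
\end{itemize}
Thus $a$ is quasiperiodic with $3N$ Diophantine frequencies.

\begin{theorem}\label{t.main}
Let $N\ge2$ and assume (H1). There exist $M>0$ and an open set $\mathcal U\subset\mathcal X_M$, which contains trigonometric polynomials and whose elements are positive for real $\theta$, with the following property. For each $A\in\mathcal U$ there are $\theta_1^*,\dots,\theta_N^*\in\TT^2$ such that, for $a=a_\phi$ as in (H2) and
\[
\Sigma_\phi:=\bigcup\big\{\{x_i=Mn\}:\ 1\le i\le N,\ n\in\ZZ,\ \phi_i+n\omega=\theta_i^*\big\},
\]
the following hold.
\begin{enumerate}
\item[(i)] If $\Sigma_\phi=\emptyset$, the only global minimizers of \eqref{e.E} are $u\equiv1$ and $u\equiv-1$.
\item[(ii)] For every $\phi$ and every global minimizer $u$, the set $\{|u|<9/10\}$ lies within a bounded distance of $\Sigma_\phi$. In particular, no global minimizer is plane-like in a direction other than $\pm e_1,\dots,\pm e_N$.
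\end{enumerate}
\end{theorem}

The set $\Sigma_\phi$ contains at most one hyperplane for each $i$. It is empty for all $\phi$ outside a countable union of translated subtori of codimension two.

The second result identifies the effective surface tension. Let $Y$ be the set of $u:\RR^N\to[-1,1]$ with $u+1\in L^2(\RR^N)$, with the $L^2$ distance. For $u\in Y$ let
\[
\mathcal F_\ve(u):=\int_{\RR^N}\Big[\frac1\ve a\Big(\frac x\ve\Big)W(u)+\frac\ve2|\nabla u|^2\Big]dx,
\]
with the value $+\infty$ if $u+1\notin H^1$.

\begin{theorem}\label{t.wulff}
In the situation of Theorem \ref{t.main}(i), there are $\sigma_1,\dots,\sigma_N>0$, independent of $\phi$, such that $\mathcal F_\ve$ $\Gamma$-converges in $Y$, as $\ve\to0$, to
\[
\mathcal F_0(u):=\int_{\partial^*\{u=1\}}\sigma(\nu)\,d\mathcal H^{N-1},\qquad \sigma(\nu):=\sum_{i=1}^N\sigma_i|\nu_i|.
\]
Here $\mathcal F_0(u):=+\infty$ unless $u\in BV_{\rm loc}(\RR^N;\{-1,1\})$. The Wulff shape is the box $\prod_i[-\sigma_i,\sigma_i]$.
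\end{theorem}

\subsection{Motivation and Connections to Aubry-Mather Theory}
The periodic theory rests on the fact that a minimizer can be compared with its exact translates. In a quasiperiodic medium there are only almost periods, and earlier results point in both directions.

For the Frenkel-Kontorova model on a quasicrystal, Gambaudo, Guiraud and Petite \cite{GGP} found minimal configurations with prescribed rotation number. Garibaldi, Petite and Thieullen \cite{GPT} obtained calibrated configurations in every environment when the interaction is locally constant in the transversal variables of the hull. Su and de la Llave \cite{SL} constructed quasiperiodic equilibria by KAM methods.

On the other side, Lions and Souganidis \cite{LS} gave a one-dimensional quasiperiodic Hamilton-Jacobi equation whose cell problem has no sublinear solution at a particular slope. The obstruction there is an infimum which is not attained. In a laminar medium this affects only interfaces parallel to the layers. To our knowledge, it was not known whether all directions can be lost in a smooth Diophantine medium, or whether some nonconstant minimizer must always remain. Theorem \ref{t.main} settles both questions.

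Theorem \ref{t.wulff} should be compared with the strict convexity of the stable norm of a smooth periodic perimeter functional (see \cite{CGN}), which rules out polyhedral Wulff shapes. In the plane, polygons do occur for periodic metrics of low regularity \cite{JTY}, and in stationary ergodic first passage percolation \cite{HM,AB,BH}. Those constructions use networks of cheap highways, and we borrow this picture. The difficulty here is that smoothness forces an interface to gain energy each time it turns a corner, while the Diophantine condition prevents us from spacing the highways at will.

\subsection{Outline of the Proofs and Discussion}
One step of our proof adapts an idea from the work of Choksi, Fonseca, Lin and Venkatraman \cite{CFLV} on the surface tension of \cite{CFHP}. The idea is to compare minimizers with a one-dimensional profile of a distance function, using the Modica-Mortola inequality, so that the diffuse problem becomes a geometric one.

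We take the distance to a periodic grid of hyperplanes, in place of a single hyperplane. The comparison shows that a minimizer has a definite sign in each cell of the grid and is determined by these signs (Section \ref{s.min}). Solutions indexed by sign patterns in high-contrast media appear earlier in the work of Byeon and Rabinowitz \cite{BR}. In Section \ref{s.err} we show that the energy of a pattern is a weighted lattice perimeter, up to a small error located where the interface is not flat. The weight of a hyperplane exceeds the optimal one by a quantity $\mu$, which is comparable to the squared distance from its phase to $\theta_i^*$.

The count behind the proof is as follows. By (H1), hyperplanes with $\mu<1/\ell$ are about $\ell$ cells apart. A piece of interface of size $\ell$ which avoids them wastes energy $\ell^{N-1}/\ell$, while its edges can recover only a small multiple of $\ell^{N-2}$. Lemma \ref{l.hardy} makes this precise on all scales at once, by a coarse-graining in the spirit of \cite{FFS}. In Section \ref{s.proofs} we move the interface onto better hyperplanes by a random sampling, and conclude that a minimizer can use only hyperplanes with $\mu=0$.

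The construction uses high contrast and $3N$ frequencies aligned with the axes. We do not claim that this number of frequencies is the smallest possible.

\section{The Distance Function and the Medium}\label{s.medium}

We choose three parameters in order: $K$ large, $\kappa_0$ small, and $M$ large. The first two depend only on $N$. Constants $c,C>0$ depend only on $N$ and $\omega$, and never on $M$, $A$ or $\phi$.

\subsection{Basic Properties of $h$ and of the Profile}
The \emph{cells} are the cubes $Q_k:=Mk+[0,M]^N$, $k\in\ZZ^N$. On $Q_0$ we set
\[
h(x):=-\log S(x),\qquad S(x):=\sum_{i=1}^N\big(e^{-x_i}+e^{x_i-M}\big),
\]
and we extend $h$ periodically. In each cell, $h$ is a smooth concave version of the distance to the boundary:
\begin{equation}\label{e.hdist}
\dist(x,\partial Q_k)-\log(2N)\le h(x)\le\dist(x,\partial Q_k).
\end{equation}
We have $\Delta S=S$ and $S\ge\sum_i|\partial_iS|\ge S-2Ne^{-M/2}$. Hence, for large $M$,
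\begin{equation}\label{e.hgrad}
|\nabla h|\le1,\qquad\Delta h=|\nabla h|^2-1,\qquad|\nabla h|^2\ge\frac1{4N}\ \text{ on }\{h\le1\}.
\end{equation}
The \emph{core} of $Q_k$ is the convex set $D_k:=Q_k\cap\{h>1\}$.

Let $\Lambda:=8N$, $p_0:=9\Lambda$ and $t_K:=1-1/K$. We define
\[
p(t):=\begin{cases}p_0e^{-K|t-1|},&t\ge t_K,\\ p_0e^{-1}e^{\Lambda(t-t_K)},&t\le t_K,\end{cases}
\qquad\psi(x):=1-\int_{h(x)}^\infty p(t)\,dt.
\]
Then $\psi<1$, and $\psi$ is $C^{1,1}$ in each cell.

\begin{lemma}\label{l.psi}
If $K$ is large, then:
\begin{enumerate}
\item[(a)] $\psi<-1$ on $\partial Q_k$;
\item[(b)] $\Delta\psi\ge\Lambda$ on $\{h<t_K,\ \psi\ge-1\}$;
\item[(c)] $\Delta\psi\ge K$ and $1-\psi\le2p_0/K\le1/20$ on $\{t_K<h<1\}$;
\item[(d)] $1-\psi=\frac{p_0}Ke^{-K(h-1)}$ and $\Delta\psi\ge-K^2(1-\psi)$ on $\{h>1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\partial Q_k$ we have $h\le0$, and $\int_0^{t_K}p=\frac9e(1-e^{-\Lambda t_K})>2$. This gives (a). By \eqref{e.hgrad},
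\[
\Delta\psi=p'(h)|\nabla h|^2+p(h)(|\nabla h|^2-1).
\]
In case (b), $p'=\Lambda p$, so $\Delta\psi\ge p$. Also $2\ge1-\psi\ge(p_0/e-p)/\Lambda$, so $p\ge\Lambda$. In case (c), $p'=Kp$ and $p\ge24N$, so $\Delta\psi\ge6K-24N$. In case (d), $p'=-Kp$, so $\Delta\psi\ge-Kp$. The statements on $1-\psi$ follow by integrating $p$.
\end{proof}

\subsection{The Set $\mathcal U$}
We define
\begin{gather*}
\alpha(x):=K^2\min\{1,K(h(x)-t_K)_+\},\qquad\beta(t):=(1-\dist(t,M\ZZ))_+,\\
V(\vartheta):=\sin^2(\pi\vartheta^1)+\sin^2(\pi\vartheta^2)\quad\text{for }\vartheta=(\vartheta^1,\vartheta^2).
\end{gather*}
Thus $\alpha=K^2$ on the cores, and $\psi\ge19/20$ wherever $\alpha>0$. Let $\kappa_0\in(0,1)$ be the constant of Lemma \ref{l.sol} below, a statement which involves only $\alpha$ and $\psi$. Fix $\kappa>0$ with $\kappa N\sup_{\mathcal S}|V(\theta_1)|\le\kappa_0/4$, and set
\begin{equation}\label{e.U}
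\mathcal U:=\Big\{A\in\mathcal X_M:\ \sup\Big|A(x,\theta)-\alpha(x)-\kappa\sum_{i=1}^N\beta(x_i)V(\theta_i)-\frac2M\Big|<\frac1M\Big\}.
\end{equation}
This is an open ball. It contains trigonometric polynomials, since $\alpha$ and $\beta$ are continuous and periodic.

From now on $A\in\mathcal U$, and we write $a_\phi=\alpha+b_\phi$. For large $M$ we have $|b_\phi|\le\kappa_0/2$ for all $\phi\in\mathcal S$, and $b_\phi\ge1/M$ for real $\phi$.

\section{Properties of Minimizers}\label{s.min}

We first compare an arbitrary function with the profile $\psi$.

\begin{lemma}\label{l.trunc}
Let $K$ be large and $a=\alpha+b$ with $0\le b\le1$. Let $u\in H^1(Q_k;[-1,1])$ be nonnegative on at least half of $D_k$. Then
\[
E(\max\{u,\psi\};Q_k)\le E(u;Q_k)-\frac14\int_{Q_k}|\nabla(\psi-u)_+|^2dx.
\]
\end{lemma}

\begin{proof}
Let $f:=(\psi-u)_+$. Then $0\le f\le2$, and $f\in H^1_0(Q_k)$ by Lemma \ref{l.psi}(a). Integrating by parts,
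\[
E(u;Q_k)-E(\max\{u,\psi\};Q_k)=\int_{Q_k}\Big[\frac12|\nabla f|^2+R\Big]dx,
\]
where $R:=f\Delta\psi+a\,(W(\psi-f)-W(\psi))$.

We claim that $R\ge0$ outside $D_k$. Since $|W'|\le2$ on $[-1,1]$, the contribution of $b$ is at least $-2f$, which settles the region $\{h<t_K\}$. In $\{t_K<h<1\}$, the contribution of $\alpha$ is nonnegative if $f\le1$, and is always at least $-K^2W(\psi)\ge-16p_0^2$. Lemma \ref{l.psi}(c) gives the claim once $K\ge2+16p_0^2$.

In $D_k$ we have $K^2\le a\le2K^2$ and $\psi\ge19/20$. Where $f\le3/2$,
\[
W(\psi-f)-W(\psi)=f(2\psi-f)\big[2(1-\psi^2)+f(2\psi-f)\big]\ge f(1-\psi)+\frac{f^2}8,
\]
so that $R\ge K^2f^2/8$. Where $f>3/2$,
\[
R\ge-3K^2(1-\psi)=-3p_0Ke^{-K(h-1)}.
\]
Let $G:=\min\{(2f-2)_+,1\}$. On $\{1<f<3/2\}$, the Modica-Mortola inequality gives $\frac14|\nabla f|^2+\frac18K^2f^2\ge\frac K6|\nabla G|$. It therefore suffices to prove that
\begin{equation}\label{e.trace}
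\int_{D_k}Ke^{-K(h-1)}G\,dx\le C_N\int_{D_k}|\nabla G|\,dx
\end{equation}
with $C_N$ independent of $K$ and $M$, and then to take $K\ge18p_0C_N$.

Let $x_0$ be the center of $Q_k$. The field $X:=(e^{-K(h-1)}-1)(x-x_0)/M$ vanishes on $\partial D_k$, and $|X|\le\sqrt N$ in $D_k$. By concavity and \eqref{e.hdist},
\[
\nabla h\cdot(x_0-x)\ge h(x_0)-h\ge M/4-(h-1).
\]
Hence $\operatorname{div}X\ge\frac K4e^{-K(h-1)}-\frac{N+1}M$. Moreover, $G=0$ where $u\ge0$, so the Poincar\'e inequality on the convex set $D_k$ gives $\int_{D_k}G\le C_NM\int_{D_k}|\nabla G|$. Integrating $G\operatorname{div}X$ by parts yields \eqref{e.trace}.
\end{proof}

The parameter $K$ is now fixed. A \emph{pattern} is a map $s:\ZZ^N\to\{-1,1\}$. We set
\[
\cK_s:=\{u:\RR^N\to[-1,1]\ :\ s(k)u\ge\psi\text{ in }Q_k\text{ for every }k\},
\]
and we let $\cK_s^+$ be the set of continuous complex functions within uniform distance $1/100$ of $\cK_s$.

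\begin{lemma}\label{l.sol}
There is $\kappa_0\in(0,1)$ such that, for every pattern $s$ and every continuous complex $b$ with $|b|\le\kappa_0$, the equation
\begin{equation}\label{e.EL}
\Delta u=(\alpha+b)W'(u)\quad\text{in }\RR^N
\end{equation}
has exactly one solution $u_{s,b}\in\cK_s^+$. It depends holomorphically on $b$, and it lies in $\cK_s$ if $b\ge0$. If $s=s'$ on all cells meeting $y+(-r,r)^N$, and $|b-b'|\le\eta$ on this cube, then
\begin{equation}\label{e.loc}
|u_{s,b}(y)-u_{s',b'}(y)|\le C(\eta+e^{-cr}).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step A.} We begin with a linear estimate. Let $t_0:=1+\log(2N)$. Fix $0\le\chi\in C^2_c(\RR)$ with $\chi''\le\frac1{2N}$ on $\RR$ and $\chi''\le-1$ on $[-t_0,t_0]$. Extend it $M$-periodically from $[-M/2,M/2]$, and let $\zeta:=1+\sum_i\chi(x_i)$. Outside the cores, some coordinate is within $t_0$ of $M\ZZ$, by \eqref{e.hdist}. Hence $-\Delta\zeta+4\alpha\zeta\ge1/2$ everywhere.

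For small $c_1,c>0$, the operator $\mathcal L:=-\Delta+4\alpha-c_1$ then satisfies
\begin{equation}\label{e.super}
\mathcal L\zeta\ge\frac14,\qquad\mathcal L\Big(\zeta\sum_i\cosh(c(x_i-y_i))\Big)\ge0.
\end{equation}
In particular, $\mathcal L$ obeys the maximum principle on bounded domains. Using the functions in \eqref{e.super} as barriers, we find for continuous $w\ge0$ that
\begin{equation}\label{e.lin}
\mathcal Lw\le\eta\ \text{ in }y+(-r,r)^N\quad\Longrightarrow\quad w(y)\le C(\eta+e^{-cr}\sup w).
\end{equation}

\textbf{Step B.} Let $u\in\cK_s^+$ and $u'\in\cK_{s'}^+$ solve \eqref{e.EL} with $b$ and $b'$. Their difference $g$ satisfies
\[
\Delta g=(\alpha+b)Hg+(b-b')W'(u'),\qquad H:=4(u^2+uu'+u'^2-1).
\]
We have $|H|\le20$. In a cell where $s=s'$, we also have $\operatorname{Re}H\ge4$ on $\{\alpha>0\}$. If $20\kappa_0\le c_1$, Kato's inequality gives $\mathcal L|g|\le C|b-b'|$ in the cube. Now \eqref{e.lin} yields \eqref{e.loc} and, as $r\to\infty$, uniqueness.

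\textbf{Step C.} Let $b\ge0$. By Lemma \ref{l.psi}, the smallest element of $\cK_s$, which is $\max\{\psi,-1\}$ in the positive cells and $-1$ in the others, is a subsolution of \eqref{e.EL}. Likewise, the largest element is a supersolution. So there is a solution in $\cK_s$.

For complex $b$, let $v:=u_{s,0}$ and $L:=-\Delta+\alpha W''(v)$. Since $\alpha W''(v)\ge4\alpha$, Step A shows that $L$ has an inverse on bounded continuous functions, of norm at most $C$. The function $v+f$ solves \eqref{e.EL} if
\[
f=-L^{-1}\big[\alpha\big(W'(v+f)-W'(v)-W''(v)f\big)+bW'(v+f)\big].
\]
If $\varrho\le1/100$ is small, and then $\kappa_0$ is small, the right side is a contraction of $\{\|f\|_\infty\le\varrho\}$. It is polynomial in $(f,b)$, so its fixed point is holomorphic in $b$.
\end{proof}

Constant patterns correspond to the solutions $\pm1$. Interior estimates give $|\nabla u_{s,b}|\le C$, and they transfer the exponential decay in \eqref{e.loc} to gradients.

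Fix a real phase $\phi$, and write $a=a_\phi$ and $u_s:=u_{s,b_\phi}$. If $s$ and $s'$ differ at finitely many sites, then $u_s-u_{s'}$ decays exponentially. So
\[
\mathcal E(s,s'):=M^{1-N}\lim_{R\to\infty}\big[E(u_s;(-R,R)^N)-E(u_{s'};(-R,R)^N)\big]
\]
exists. We integrate by parts, using \eqref{e.EL} and $W(u)-\frac12uW'(u)=1-u^4$, to obtain
\begin{equation}\label{e.rho}
\mathcal E(s,s')=M^{1-N}\int_{\RR^N}(\rho_s-\rho_{s'})\,dx,\qquad\rho_s:=a\,(1-u_s^4).
\end{equation}
We call $s$ a \emph{majority pattern} of $u$ if $s(k)u\ge0$ on at least half of $D_k$, for every $k$. Every $u$ has one.

\begin{proposition}\label{p.red}
Let $s$ be a majority pattern of $u$.
\begin{enumerate}
\item[(i)] If $u$ is a global minimizer, then $u=u_s$, and $\mathcal E(s,s')\le0$ whenever $s'$ differs from $s$ at finitely many sites.
\item[(ii)] If $u\in Y$ and $u+1\in H^1$, then $\{s=1\}$ is finite and $E(u;\RR^N)\ge E(u_s;\RR^N)$.
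\end{enumerate}
\end{proposition}

\begin{proof}
(i) Lemma \ref{l.trunc}, applied to $s(k)u$, and minimality give $u\in\cK_s$. As $u$ solves \eqref{e.EL}, it equals $u_s$. The inequality follows by cutting off $u_{s'}-u_s$ at a large radius.

(ii) Each positive cell contributes at least $|D_0|/2$ to $\int(u+1)^2$, so there are finitely many. Applying Lemma \ref{l.trunc} in every cell, we may assume that $u\in\cK_s$. This does not increase $u+1$ in the negative cells, so $g:=u-u_s\in H^1$. We have $W''\ge-4$, and $W''(t)\ge4$ for $|t|\ge19/20$. Taylor's formula and \eqref{e.EL} give
\[
E(u;\RR^N)-E(u_s;\RR^N)\ge\frac12\int\big[|\nabla g|^2+(4\alpha-c_1)g^2\big]dx.
\]
The right side is nonnegative, as one sees by testing $\mathcal L\zeta\ge0$ with $g^2/\zeta$.
\end{proof}

\section{The Lattice Energy and Bounds on the Error Term}\label{s.err}

A \emph{plane} will mean a hyperplane $\{x_i=Mn\}$ with $n\in\ZZ$. A pattern is \emph{flat} if it is constant on each side of one plane; this includes the constant patterns. The \emph{face} $f=(i,k)$ is the common face of $Q_{k-e_i}$ and $Q_k$. It is a \emph{face of $s$} if $s(k-e_i)\ne s(k)$. We then set $\chi_s(f):=1$, and otherwise $\chi_s(f):=0$. The \emph{column} of $f$ is $C_f:=Q_k+\RR e_i$. Finally, $B_n(k):=\{l\in\ZZ^N:|l-k|_\infty\le n\}$.

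\subsection{The Cost of a Plane}
For $\theta\in\mathcal S$, let $\rho^i_\theta$ be the density in \eqref{e.rho} for the medium $a_\theta$ and the flat pattern which changes sign across $\{x_i=0\}$. Comparison with the constant patterns in \eqref{e.loc} gives
\begin{equation}\label{e.decay}
|\rho^i_\theta(x)|\le Ce^{-c|x_i|}.
\end{equation}
Thus
\[
T_i(\theta):=M^{1-N}\int_{C_{(i,0)}}\rho^i_\theta\,dx
\]
is holomorphic and bounded by $C$ on $\mathcal S$. Let $\overline T_i(\theta_i)$ be its average over $\theta_j\in\TT^2$, $j\ne i$. For $k\in\ZZ^N$ we write $k\omega:=(k_1\omega,\dots,k_N\omega)$, so that $a_\phi(\cdot+Mk)=a_{\phi+k\omega}$.

\begin{lemma}\label{l.plane}
For large $M$, the function $\overline T_i$ attains its minimum $\sigma_i$ over $\TT^2$ at a single point $\theta_i^*$. Moreover, $c\le\sigma_i\le C$ and
\begin{equation}\label{e.quad}
c\dist(\vartheta,\theta_i^*)^2\le\overline T_i(\vartheta)-\sigma_i\le C\dist(\vartheta,\theta_i^*)^2.
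\end{equation}
There are also real functions $G_{ij}$ on $(\TT^2)^N$, with $|G_{ij}|\le CM^{-1/4}$, such that
\begin{equation}\label{e.cob}
T_i(\theta)-\overline T_i(\theta_i)=\sum_{j\ne i}\big[G_{ij}(\theta+e_j\omega)-G_{ij}(\theta)\big].
\end{equation}
\end{lemma}

\begin{proof}
For $|t|<\kappa_0$, let $v_t$ be the solution with the same flat pattern and $b=t\beta(x_i)$. Define $g(t)$ from $v_t$ as $T_i$ was defined above. Then $g$ is holomorphic and $|g|\le C$.

By uniqueness, $v_t$ is odd in $x_i$ and $M$-periodic in the other variables. For $t\ge0$, integration by parts shows that $M^{N-1}g(t)$ is the energy of $v_t$ in the column. Since $v_t$ is a critical point,
\[
g'(t)=M^{1-N}\int_{C_{(i,0)}}\beta(x_i)W(v_t)\,dx\ge c,
\]
where we used that $v_t=0$ on $\{x_i=0\}$ and $|\nabla v_t|\le C$. Also $g(0)\ge c$, because on at least half of the lines in the column, $|v_0|$ rises from $0$ to $19/20$ within distance $t_0$.

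We next compare $\rho^i_\theta$ with the density of $v_t$ for $t=\kappa V(\theta_i)$. Both satisfy \eqref{e.decay}. Suppose that $|y_i|\le\sqrt M$ and that $\dist(y_j,M\ZZ)\ge2\sqrt M$ for all $j\ne i$. By \eqref{e.U}, we may apply \eqref{e.loc} with $r=\sqrt M$ and $\eta=CM^{-1/2}$. Taking the geometric mean with \eqref{e.decay}, the densities differ at $y$ by at most $CM^{-1/4}e^{-c|y_i|}$. The rest of the column contributes at most $CM^{N-3/2}$. Hence
\begin{equation}\label{e.frozen}
|T_i(\theta)-g(\kappa V(\theta_i))|\le CM^{-1/4}\quad\text{on }\mathcal S.
\end{equation}

By Cauchy's estimates, $\overline T_i$ is $CM^{-1/4}$-close to $g(\kappa V)$ in $C^2(\TT^2)$. The latter function is bounded in $C^3$, satisfies $g(\kappa V)-g(0)\ge cV$, and has Hessian at least $cI$ at $0$, all uniformly in $M$. This proves the assertions on $\overline T_i$.

By \eqref{e.frozen}, the Fourier coefficient of $T_i-\overline T_i$ of index $m\in(\ZZ^2)^N$ is at most $CM^{-1/4}e^{-|m|}$. It vanishes unless $m_j\ne0$ for some $j\ne i$. Assign each mode to the first such $j$ and divide it by $e^{2\pi\sqrt{-1}\,m_j\cdot\omega}-1$. By (H1) the resulting series converge, and they define the $G_{ij}$.
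\end{proof}

The \emph{excess} of the plane $\{x_i=Mn\}$ is
\[
\mu:=\overline T_i(\phi_i+n\omega)-\sigma_i\ge0.
\]
It vanishes exactly for the planes in $\Sigma_\phi$. For a face $f=(i,k)$, we let $\mu_f$ be the excess of its plane, and $\sigma_f:=\sigma_i$.

\begin{proposition}\label{p.lattice}
There are functions $r_k$ of the pattern, $k\in\ZZ^N$, such that
\begin{equation}\label{e.lattice}
\mathcal E(s,s')=\sum_f(\sigma_f+\mu_f)\big(\chi_s(f)-\chi_{s'}(f)\big)+\sum_k\big(r_k(s)-r_k(s')\big)
\end{equation}
whenever $s$ and $s'$ differ at finitely many sites. They vanish on flat patterns. With $\delta:=CM^{-1/4}$, they satisfy $|r_k|\le\delta$ and, for all patterns and all $n\ge1$,
\begin{equation}\label{e.ql}
s=s'\text{ on }B_n(k)\quad\Longrightarrow\quad|r_k(s)-r_k(s')|\le\delta e^{-n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho^f$ be the density of a flat pattern which changes sign across the plane of $f$. Set $\tilde\rho_s:=\sum_f\chi_s(f)\mathbf 1_{C_f}\rho^f$, and define
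\begin{multline*}
r_k(s):=M^{1-N}\int_{Q_k}(\rho_s-\tilde\rho_s)\,dx\\
+\sum_i\sum_{j\ne i}G_{ij}(\phi+k\omega)\big[\chi_s(i,k-e_j)-\chi_s(i,k)\big].
\end{multline*}
For $f=(i,k)$ we have $M^{1-N}\int_{C_f}\rho^f=T_i(\phi+k\omega)$. So \eqref{e.lattice} follows from \eqref{e.rho}, \eqref{e.cob} and a summation by parts. Both terms of $r_k$ vanish on flat patterns.

The second term is at most $CM^{-1/4}$ and depends only on $s|_{B_1(k)}$. If $s=s'$ on $B_n(k)$, then by \eqref{e.loc} and \eqref{e.decay} the first terms differ by at most $CMe^{-cMn}$. This gives \eqref{e.ql}.

To bound the first term, let $d(y)$ be the distance from $y$ to the second nearest plane. On the cells meeting $y+(-d(y),d(y))^N$, the pattern $s$ agrees with a flat pattern, for which $\rho=\tilde\rho$. Hence $|\rho_s-\tilde\rho_s|(y)\le Ce^{-cd(y)}$ for a.e.\ $y$, again by \eqref{e.loc} and \eqref{e.decay}. The integral of this bound over $Q_k$ is at most $CM^{N-2}$.
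\end{proof}

\subsection{The Excess Controls the Error}
By the transference theorems in \cite[Chapter V]{C}, (H1) has two consequences. First, $\dist(n\omega,\ZZ^2)\ge c|n|^{-1/2}$ for $n\in\ZZ\setminus\{0\}$. Second, any $L$ consecutive multiples of $\omega$ are $CL^{-1/2}$-dense in $\TT^2$.

Fix a constant $\lambda_0$, independent of $M$, which is larger than every excess, and set $\lambda_j:=2^{-j}\lambda_0$. A \emph{$j$-plane} is a plane with $\mu<\lambda_j$. By \eqref{e.quad} and the two facts above,
\begin{equation}\label{e.gaps}
\text{consecutive parallel $j$-planes are between $c2^j$ and $C2^j$ cells apart.}
\end{equation}
Identifying cells with sites, the $j$-planes cut $\ZZ^N$ into boxes, which we call \emph{$j$-blocks}. These partitions are nested, and the $0$-blocks are single sites. Let $P_j$ denote averaging over $j$-blocks. Joining two sites of a $j$-block $Z$ by changing one coordinate at a time gives the Poincar\'e inequality
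\begin{equation}\label{e.poinc}
\sum_{Z}|s-P_js|\le C2^j\,\#\{\text{faces of $s$ interior to }Z\}.
\end{equation}

Fix $J\ge1$. For a box $B\subset\ZZ^N$, let $j(B)$ be the smallest $j\le J$ such that at most one $j$-plane cuts $B$, with $j(B):=J$ if there is no such $j$. We say that $s$ is \emph{flat on $B$} if it agrees on $B$ with a flat pattern. If at most one $j$-plane cuts $B$, then $P_js$ is constant on each side of it within $B$. Therefore
\begin{equation}\label{e.nonflat}
j(B)<J\text{ and $s$ is not flat on }B\quad\Longrightarrow\quad\sum_B|s-P_{j(B)}s|\ge1.
\end{equation}

\begin{lemma}\label{l.hardy}
Let $s$ be a pattern, let $U$ be a finite union of $J$-blocks, and let $F$ be the set of faces of $s$ interior to one of these blocks. Then, for all $n\ge1$,
\[
\sum_{k\in\ZZ^N}\ \sum_{B_n(k)\cap U}\big|s-P_{j(B_n(k))}s\big|\le Cn^{N+2}\sum_{f\in F}\mu_f.
\]
\end{lemma}

\begin{proof}
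Let $d_j:=P_js-P_{j+1}s$, so that $s-P_{j(B)}s=\sum_{j<j(B)}d_j$. If $j<j(B_n(k))$, every site of $B_n(k)$ is within $2n+1$ cells of two different $j$-planes. By \eqref{e.gaps}, such sites make up a fraction at most $Cn^24^{-j}$ of any $j$-block. Indeed, this is trivial if $n\ge c2^j$, and otherwise the two planes are perpendicular.

The function $d_j$ is constant on $j$-blocks, and each site lies in $(2n+1)^N$ of the boxes. So the left side is at most
\[
Cn^{N+2}\sum_{j<J}4^{-j}\sum_U|d_j|.
\]
Since $d_j=P_j(s-P_{j+1}s)$, inequality \eqref{e.poinc} gives
\[
\sum_U|d_j|\le C2^j\,\#\{f\in F:\mu_f\ge\lambda_{j+1}\}.
\]
Finally, the sum of $2^{-j}$ over those $j$ with $\lambda_{j+1}\le\mu_f$ is at most $C\mu_f$.
\end{proof}

\section{The Proofs of Theorem \ref{t.main} and Theorem \ref{t.wulff}}\label{s.proofs}

The next lemma moves an interface onto the $J$-planes. Call a block of $U$ a \emph{boundary block} if it is adjacent to $\ZZ^N\setminus U$.

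\begin{lemma}\label{l.round}
Let $s$ be the pattern of a global minimizer. Let $U$ be a box which is a union of $J$-blocks, let $F$ be as in Lemma \ref{l.hardy}, and let $F^\partial\subseteq F$ consist of the faces in boundary blocks. Then
\begin{equation}\label{e.round}
\sum_{f\in F}(\mu_f-\lambda_J)\le C\delta\sum_{f\in F}\mu_f+C4^J\sum_{f\in F^\partial}\mu_f.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step A.} We define a random competitor. The $J$-planes divide each coordinate axis of $\ZZ^N$ into intervals. Choose one point uniformly in each interval, independently. For $l\in\ZZ^N$, let $t(l)$ be obtained by replacing each coordinate of $l$ by the point chosen in its interval. Set
\[
s':=s\circ t\ \text{ on }U,\qquad s':=s\ \text{ outside }U.
\]
Then $s'$ is constant on the $J$-blocks of $U$. Since $t(l)$ is uniform in the block of $l$, and $s$ takes the values $\pm1$,
\begin{equation}\label{e.mean}
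\mathbb E|s(l)-s'(l)|=|s(l)-P_Js(l)|\quad\text{for }l\in U.
\end{equation}
Let $U^\partial$ be the union of the boundary blocks. By \eqref{e.poinc}, and since $\mu_f\ge\lambda_J$ on $F$,
\begin{equation}\label{e.bdry}
\Xi:=\sum_{U^\partial}|s-P_Js|\le C4^J\sum_{f\in F^\partial}\mu_f.
\end{equation}

\textbf{Step B.} We estimate the first sum in \eqref{e.lattice}. By \eqref{e.mean}, the faces between $U$ and its complement contribute at most $C\Xi$ in absolute value, in expectation.

Let $\ell$ be a lattice line in direction $e_i$, restricted to $U$. Let $\ell^*$ be the parallel line obtained by applying $t$ to the other coordinates. A face of $s'$ on $\ell$ lies on a $J$-plane. It forces $s$ to have a face $f$ on $\ell^*$ between the points chosen in the two adjacent intervals. Distinct faces of $s'$ on $\ell$ give distinct faces $f$.

Either $f$ lies on the same plane, or $\mu_f\ge\lambda_J$. In both cases, the face of $s'$ costs at most $\sigma_f+\min\{\mu_f,\lambda_J\}$. Each line occurs as $\ell^*$ once on average. So the expected cost of the faces inside $U$ drops by at least $\sum_F(\mu_f-\lambda_J)$ when $s$ is replaced by $s'$.

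\textbf{Step C.} We estimate the second sum. Let $\mathcal A_{k,n}$ be the event that $s\ne s'$ somewhere in $B_n(k)$, and at least one of $s,s'$ is not flat on $B_n(k)$. Outside this event, $|r_k(s)-r_k(s')|\le2\delta e^{-n}$, by Proposition \ref{p.lattice}. Considering the first $n$ for which the event occurs, we get
\begin{equation}\label{e.rk}
|r_k(s)-r_k(s')|\le6\delta\sum_{n\ge1}e^{-n}\mathbf 1_{\mathcal A_{k,n}}.
\end{equation}
With $B=B_n(k)$, we claim that
\begin{equation}\label{e.prob}
\mathbb P(\mathcal A_{k,n})\le\sum_{B\cap U}|s-P_{j(B)}s|+\sum_{B\cap U^\partial}|s-P_Js|.
\end{equation}
If $j(B)=J$ or $B\cap U\subseteq U^\partial$, this follows from \eqref{e.mean}. Otherwise $B$ meets $U\setminus U^\partial$ and is cut by at most one $J$-plane. Then $B\subseteq U$ and $s'$ is flat on $B$. So the event can occur only if $s$ is not flat on $B$, and \eqref{e.nonflat} applies.

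By \eqref{e.rk}, \eqref{e.prob} and Lemma \ref{l.hardy},
\[
\mathbb E\sum_k|r_k(s)-r_k(s')|\le C\delta\sum_{f\in F}\mu_f+C\Xi.
\]
Proposition \ref{p.red}(i) gives $\mathcal E(s,s')\le0$. Taking expectations in \eqref{e.lattice} and using \eqref{e.bdry}, we arrive at \eqref{e.round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $u$ be a global minimizer, so that $u=u_s$ by Proposition \ref{p.red}. Let $m_J(R)$ be the sum of $\mu_f$ over the faces of $s$ interior to $B_R(0)$ with $\mu_f\ge\lambda_J$. It is nondecreasing in $J$ and $R$, and $m_J(R)\le CR^N$ for $R\ge1$.

Let $L\le C2^J$ be the largest side of a $J$-block. For an integer $R>L$, apply Lemma \ref{l.round} to the union $U$ of the $J$-blocks meeting $B_R(0)$. Then $U\subseteq B_{R+L}(0)$, and the boundary blocks do not meet $B_{R-L}(0)$. If $\mu_f\ge\lambda_{J-1}$, then $\mu_f-\lambda_J\ge\mu_f/2$. Hence
\[
m_{J-1}(R)\le C\delta\,m_J(R+L)+C4^J\big[m_J(R+L)-m_J(R-L)\big].
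\]
Fix an integer $R_0\ge1$, and average over $R=R_0+(2l-1)L$ for $1\le l\le\lceil4^J/\delta\rceil$. The last term telescopes, and we obtain
\[
m_{J-1}(R_0)\le C_*\delta\,m_J\big(R_0+C8^J/\delta\big),
\]
with $C_*$ independent of $M$.

We now take $M$ so large that $8^NC_*\delta<1$. Iterating from a fixed level $j$,
\[
m_j(R_0)\le(C_*\delta)^{J-j}\,C\big(R_0+C8^J/\delta\big)^N\longrightarrow0\quad\text{as }J\to\infty.
\]
As $j$ and $R_0$ are arbitrary, every face of $s$ has zero excess, and so lies in $\Sigma_\phi$.

If $\Sigma_\phi=\emptyset$, then $s$ is constant and $u\equiv\pm1$. In general, \eqref{e.loc} gives
\[
1-|u(y)|\le Ce^{-c\dist(y,\Sigma_\phi)},
\]
which is the first claim of (ii). A plane-like minimizer has a zero on each normal segment crossing its slab. If $\nu$ is not a coordinate direction, some of these segments are arbitrarily far from $\Sigma_\phi$, and the second claim follows.
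\end{proof}

\begin{proof}[Proof of Theorem \ref{t.wulff}]
Let $s$ be a pattern with $\{s=1\}$ finite. Taking $s'\equiv-1$ in \eqref{e.lattice}, and arguing as for \eqref{e.rk}, we have
\begin{equation}\label{e.total}
\Big|M^{1-N}E(u_s;\RR^N)-\sum_f(\sigma_f+\mu_f)\chi_s(f)\Big|\le6\delta\sum_{n\ge1}e^{-n}\mathcal N_n(s),
\end{equation}
where $\mathcal N_n(s)$ is the number of $k$ such that $s$ is not flat on $B_n(k)$.

For fixed $n$ there are finitely many such boxes. Since $\Sigma_\phi=\emptyset$, they all have $j(B)<J$ when $J$ is large. By \eqref{e.nonflat} and Lemma \ref{l.hardy},
\[
\mathcal N_n(s)\le Cn^{N+2}\sum_f\mu_f\chi_s(f).
\]
Thus, for large $M$,
\begin{equation}\label{e.lower}
E(u_s;\RR^N)\ge M^{N-1}\sum_f\sigma_f\chi_s(f).
\end{equation}

\emph{Lower bound.} Let $u_\ve\to u$ in $Y$ with $\mathcal F_\ve(u_\ve)$ bounded. Let $s_\ve$ be a majority pattern of $u_\ve(\ve\,\cdot)$, and let $w_\ve:=s_\ve(k)$ on $\ve Q_k$. By Proposition \ref{p.red}(ii) and \eqref{e.lower},
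\[
\mathcal F_\ve(u_\ve)\ge\mathcal F_0(w_\ve)=\frac12\sum_i\sigma_i|\partial_iw_\ve|(\RR^N).
\]
By lower semicontinuity, it remains to show that $w_\ve\to u$.

Suppose that $v:Q_k\to[-1,1]$ is nonnegative on at least half of $D_k$, and let $G:=\int_0^{v_-}\sqrt{W(t)}\,dt$. Then $(1-v)^2\le C(W(v)+G)$, and $G$ vanishes on a fixed fraction of $Q_k$. The Poincar\'e and Modica-Mortola inequalities give
\[
\int_{Q_k}(1-v)^2dx\le C_ME(v;Q_k).
\]
Summing over the cells, $\|u_\ve-w_\ve\|_{L^2}^2\le C_M\,\ve\,\mathcal F_\ve(u_\ve)\to0$.

\emph{Upper bound.} Averaging $u$ over a fine grid of cubes does not increase any of the total variations $|\partial_iu|(\RR^N)$. By the coarea formula and a diagonal argument, we may therefore assume that $\{u=1\}$ is a finite union of coordinate cubes.

Choose $J=J(\ve)\to\infty$ with $\ve2^J\to0$. Move each of the finitely many hyperplanes bounding the cubes of $\ve^{-1}\{u=1\}$ to the nearest parallel $J$-plane. This defines patterns $s_\ve$, and $u_{s_\ve}(\cdot/\ve)\to u$ in $Y$ by \eqref{e.gaps} and \eqref{e.loc}.

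All faces of $s_\ve$ have excess less than $\lambda_J$, which tends to zero. A box on which $s_\ve$ is not flat meets $\{s_\ve=1\}$ and is cut by two of the moved hyperplanes. So $\mathcal N_n(s_\ve)\le C_{u,M}\,n^N\ve^{2-N}$. Multiplying \eqref{e.total} by $(\ve M)^{N-1}$, we conclude that $\mathcal F_\ve(u_{s_\ve}(\cdot/\ve))\to\mathcal F_0(u)$.
\end{proof}

\end{document}
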